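# Infrared freedom and triviality for QED in d=4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study noncompact lattice QED in $d=4$ with $N$ Wilson fermions and small bare charge $e$. The renormalization group flow is controlled at all scales, with a massless photon, unbounded fields, and fermion masses down to the critical one. The main result is Landau's formula
$$e(s)^{-2}\approx e^{-2}+\frac{N}{6\pi^2}\log\min(s,m_R^{-1})$$
for the charge at distance $s$, uniformly in the volume and with no restriction on $e^2\log s$. Hence charge is completely screened at the critical mass, and the continuum limit has zero charge.

## 1 Introduction

In [1] Dimock controlled the renormalization group flow of weakly coupled lattice quantum electrodynamics (QED) in $d=3$ and deduced a stability bound in a fixed volume. That model is super-renormalizable, and its Maxwell action needs no renormalization. Here we treat the physical dimension $d=4$. The prediction of Landau, Abrikosov, Khalatnikov and Pomeranchuk [2], [3] is that vacuum polarization makes the inverse squared charge grow logarithmically with distance, so that no charge survives when the cutoff is removed. We prove this for all sufficiently small bare charges.

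The model is the four dimensional version of the one in [1]. It lives on the unit lattice $(\mathbb Z/\ell\mathbb Z)^4$, with $\ell$ a power of $3$. The gauge field is a real one-form $A$ with field strength $F=dA$. There are $N\ge1$ flavors of four component Grassmann fields $\psi,\bar\psi$, with the Wilson–Dirac operator
$$(D(A;m)\psi)(x)=(4+m)\psi(x)-\frac12\sum_{\mu,\pm}(1\mp\gamma_\mu)e^{iA(x,x\pm\hat\mu)}\psi(x\pm\hat\mu).$$
The generating function is
$$Z(\theta,f)=\int dF\int D\psi\ \exp\Big(\langle f,F\rangle-\frac1{2e^2}\|F\|^2-\langle\bar\psi,D(A;m)\psi\rangle\Big).\tag{1}$$
Here $dF$ is Lebesgue measure on exact two-forms, and $A$ is any potential for $F$ with mean value $\theta/\ell$. The vector $\theta\in\mathbb R^4$ twists the fermion boundary conditions. We always take $\theta_4=\pi$, which is the antiperiodic condition in time. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, and norms of fields are unweighted $\ell^2$ norms unless marked otherwise.

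The closest earlier work is by Dimock [4], who studied infrared asymptotic freedom for lattice QED with a restriction to bounded fields. Dimock and Hurd [5] gave a complete infrared analysis for heavy fermions. Mastropietro has non-perturbative results for a massive vector field; see [6], which also reviews the order by order results for a massless photon. Lüscher [7] argued for an upper bound on the renormalized charge, and simulations support triviality [8]. For $\varphi^4_4$ the corresponding theorems are [9], [10] at weak coupling and [11] in general. In those models the field strength renormalization stays bounded at weak coupling. In QED it diverges.

This divergence creates a large field problem. After $k$ steps with scale factor $L$, the Maxwell action has a coefficient $\beta_k\approx e^{-2}+bk\log L$, where
$$b=\frac N{6\pi^2}.$$
But the fermion determinant is bounded, so a very large field is suppressed only by the bare action. Relative to the running Gaussian the interaction therefore grows like $\exp(\frac12(\beta_k-e^{-2})\|F\|^2)$. For large $k$ this cancels almost all of the Gaussian.

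We control this growth with a regulator which is roughly $\exp(\frac12\alpha_k\sum(|F|-\lambda_k)_+^2)$, where $\alpha_k/\beta_k$ may tend to one. Its product with the Gaussian still decays exponentially, the exponent being Huber's function [12]. We define the regulator as a Legendre transform. In this form one sees that integrating out a scale preserves $\alpha_k$ and raises the threshold $\lambda_k$ by a factor of order $L^2$. That gain pays for the other errors, and no record of earlier large field regions is needed.

The remaining tools are adapted from earlier work. The fermion block transformation is a smooth version of that in [13]. Polymer expansions with regulators and small sets come from Brydges and Yau [14]. Ultralocal fluctuation integrals, and field weights which are powers of the coupling, are used as in Balaban's method [1]. Regulators defined implicitly, so as to be stable under integration with a fixed Gaussian, appear in [15].

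Theorem 1 controls the flow and theorem 2 draws the consequences. The appendices concern free fields. They are independent of the text and can be read first.

## 2 Statement of results

### 2.1 general structure

Fix $N$ and a small number $\delta>0$, and put $r=10+12/\delta$. Then choose, in this order, a large power $L$ of $3$ with $b\log L\ge 1$, a small $m_*>0$, and a small $e$. Constants $O(1)$ do not depend on $L$, while constants $C$ may depend on $L$ and $m_*$. Neither depends on $e,m,k,\ell,\theta$.

After $k$ steps we are on a unit lattice torus of side $\ell_k=\ell/L^k$. We use the following parameters, usually without the index $k$:
$$t=e^{-2}+k,\qquad \varepsilon=t^{-1/50},\qquad \lambda=\varepsilon^{-1}\beta^{-1/2},\qquad h=\varepsilon^{-15}\beta^{-1/2}.$$
Also $M$ is the largest power of $3$ not exceeding $t^\delta$, and $R=M^{1/2}$. As long as fermions are present $\beta$ will be comparable to $t$, so that $\lambda$ is of order $\varepsilon^{24}$ and $h$ is of order $\varepsilon^{10}$.

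We write $x\lesssim y$ if $x\le CM^cy$ with an absolute exponent $c$. The number $\delta$ is chosen so that $M^c\le\varepsilon^{-1/10}$ for the finitely many $c$ which occur. A kernel is *tiny* if its absolute row and column sums, weighted with $(1+\text{diameter})^2$, are at most $Ct^{-6}$.

We will show that, up to a nonzero factor independent of $\theta$, we have $Z(\theta,0)=\int dF\int D\psi\,\rho_k$, where $A$ has mean $\theta/\ell_k$ and
$$\rho_k=\exp\Big(-\frac{\beta_k}2\|T_k^RF\|^2-\langle\bar\psi,D_k^R(A;m_k)\psi\rangle\Big)\sum_XK_k(X;A,\psi).\tag{2}$$
The entries are as follows.

- $T_k$ is a convolution with $1\le T_k\le O(1)$, and $D_k$ is a block averaged Dirac operator. The superscript $R$ denotes a truncation to range $R$ which respects gauge invariance. These operators are defined in the appendices.

- A *block* is a cube of side $M$ centered on $M\mathbb Z^4$. The sum is over *polymers* $X$, that is unions of blocks, and $|X|$ is the number of blocks. Blocks which touch, even at a corner, are connected. A polymer is *small* if it is connected and $|X|\le16$. The $M/4$ neighborhood of $X$ is denoted $X^+$.

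- $K(\emptyset)=1$, and $K(X)$ factors over the connected components of $X$. It depends only on the fields in $X^+$. It is invariant under the gauge transformations $A\to A+d\chi$, $\psi\to e^{-i\chi}\psi$, $\bar\psi\to\bar\psi e^{i\chi}$.

- $K$ is *symmetric*. This means that it respects flavor rotations, the lattice symmetries which preserve the blocks, charge conjugation, and complex conjugation. On the kernel of a fermion bilinear the last two act by
$$\mathcal T(A)\to\mathsf C^{-1}\mathcal T(-A)^{\mathsf T}\mathsf C,\qquad \mathcal T(A)\to\mathsf B^{-1}\overline{\mathcal T(-\bar A)}\,\mathsf B,$$
where $\mathsf C\gamma_\mu\mathsf C^{-1}=-\gamma_\mu^{\mathsf T}$ and $\mathsf B\gamma_\mu\mathsf B^{-1}=\bar\gamma_\mu$. All our constructions commute with these symmetries.

### 2.2 norms

Let $S$ be the truncation of $T^{-2}$ to range $R$. For a real two-form $F$ define
$$\mathcal E_\lambda(X,F)=\sup_{\operatorname{supp}f\subset X^+}\Big\{\langle f,F\rangle-\lambda\|f\|_1-\tfrac12\langle f,Sf\rangle\Big\},\qquad w(X,F)=e^{\alpha\mathcal E_\lambda(X,F)}.\tag{3}$$
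The function $\mathcal E_\lambda$ is nonnegative and increasing in $X$. It is additive over connected components, since $S$ has range $R$.

The norm of an element of the Grassmann algebra is the sum of the absolute values of its coefficients, with a weight $\varepsilon^{-1}$ for each generator. Let $\mathbb B$ be the set of complex one-forms with $|\dot A|<Mh$ and $|d\dot A|<h$ everywhere. We require $K(X)$ to be analytic in the tube $\{A+\dot A: A\text{ real},\ \dot A\in\mathbb B\}$, and define
$$\|K(X)\|_A=\sup_{\dot A\in\mathbb B}\|K(X;A+\dot A)\|,\qquad\|K(X)\|=\sup_{A\text{ real}}\frac{\|K(X)\|_A}{w(X,dA)},$$
$$\|K\|=\sup_B\sum_{X\supset B}\nu(X)\|K(X)\|,\qquad\nu(X)=\varepsilon^{-(|X|-16)_+}.$$
Here $B$ is a block and $X$ is connected.

For small $X$ we also measure the terms of lowest order. Let $K^0=K(X;0,0)$, let $K^\gamma(A)$ be the term quadratic in $A$ at $\psi=0$, and let $K^\psi(\bar f,f)$ be the fermion bilinear term at $A=0$. On the smallest box containing $X^+$ consider test fields with
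$$|\nabla^idA|\le hM^{-i}\quad(i\le1),\qquad|\nabla^if|,\ |\nabla^i\bar f|\le\varepsilon^{-1}M^{-i}\quad(i\le2).\tag{4}$$
Define
$$[K(X)]=|K^0|+\sup|K^\gamma(A)|+\sup|K^\psi(\bar f,f)|.$$
The *local data* of $K(X)$ are $K^0$, the values of $K^\gamma$ for constant $dA$, and the values of $K^\psi$ when one argument is constant and the other is affine. Let $[K(X)]_0$ be the same seminorm with the suprema restricted to these test fields. By gauge invariance and Cauchy estimates, $[K(X)]_0\le[K(X)]\lesssim\|K(X)\|_{A=0}$.

Summing over small $X\supset B$ and taking the supremum over $B$ defines $[K]$ and $[K]_0$. The full norm is
$$|||K|||=\|K\|+M^{13}[K]+\varepsilon^{-1/2}[K]_0 .$$

### 2.3 the theorems

Let $k_*\le\infty$ be the first $k$ with $|m_k|>m_*$. If $m_{k_*}>0$ we integrate out the fermions completely at that step, and afterwards (2) has no Grassmann variables. If $m_{k_*}<0$ we stop.

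**Theorem 1.** *Let $|m|\le m_*$. There are real numbers $\beta_k,\alpha_k,m_k$, independent of $\ell$ and $\theta$, with $\beta_0=e^{-2}$ and $m_0=m$, such that the representation (2) holds as long as $\ell_k\ge81M_k$ and the flow has not stopped. Furthermore:*

1. *$|||K_k|||\lesssim\varepsilon_k^{20}$, $\ \frac12\beta_k\le\alpha_k\le\beta_k-1$, and $|\beta_{k+1}/\beta_k-1|\le t_k^{-1/2}$.*
2. *For $k<k_*$ the mass $m_{k+1}$ is continuous in $m$, and $|m_{k+1}-Lm_k|\le\varepsilon_k^{20}$.*
3. *For $k\le k_*$ we have $|\beta_k-e^{-2}-bk\log L|\le Ct_k^{149/150}$.*
4. *If $m_{k_*}>0$ then $\sum_{k\ge k_*}|\beta_{k+1}-\beta_k|\le C$.*

Call a real two-form $f$ a *test function at scale $s$* if
$$\|\nabla^if\|_1\le s^{2-i},\qquad\|\nabla^if\|_2\le s^{-i}\qquad(0\le i\le4).\tag{5}$$
Examples are fixed multiples of $s^{-2}\varphi(x/s)$, where $\varphi$ is smooth and compactly supported, or smooth and periodic with $s=\ell$. Let $\mathcal P$ be the orthogonal projection onto exact two-forms. It is the covariance of $F$ in the free Maxwell theory with unit charge.

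**Theorem 2.** (Landau's formula) *Let $e$ be sufficiently small. There is a critical mass $m_c(e)\in(-m_*,m_*)$, and for $m_c\le m\le m_*$ there are a renormalized mass $m_R\in[0,1]$ and a running charge $e(s)$, $s\ge1$, with the following properties.*

1. *$m_R=0$ at $m=m_c$, $\ m_R>0$ for $m>m_c$, and $m_R\to0$ as $m\downarrow m_c$.*

2. *The limit $e_R=\lim_{s\to\infty}e(s)$ exists, and for all $s\ge 1$*
$$\big|e(s)^{-2}-\tau\big|\le C\tau^{149/150},\qquad\tau=\frac1{e^2}+\frac N{6\pi^2}\log\min(s,m_R^{-1}).\tag{6}$$

3. *Let $\ell\ge1/e$. Then $Z(\theta,0)\ne0$. For a test function $f$ at scale $s\le\ell$ and complex $z$ with $|z|\le1/C$,*
$$\Big|\frac{Z(\theta,zf/e(s))}{Z(\theta,0)}-e^{\frac12z^2\langle f,\mathcal Pf\rangle}\Big|\le C(e^{-2}+\log s)^{-1/3}.\tag{7}$$
*For fixed $f$ of finite support the ratio has a limit as $\ell\to\infty$, independent of $\theta$.*

4. *For $\ell\ge 1/e$ and any two twists,*
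$$\frac{Z(\theta,0)}{Z(\theta',0)}=\Big(\frac{\det D(\theta/\ell;m_R)}{\det D(\theta'/\ell;m_R)}\Big)^N(1+\vartheta),\qquad|\vartheta|\le C(e^{-2}+\log\ell)^{-1/3}.\tag{8}$$

**Remarks.** Parts 3 and 4 identify $e(s)$ and $m_R$ without reference to the renormalization group. At distance $s$ the field strength is approximately a free Maxwell field of charge $e(s)$. The response to a change of boundary conditions is that of free fermions of mass $m_R$.

At $m=m_c$ we get $e(s)^2\sim6\pi^2/(N\log s)$ and $e_R=0$. For $m>m_c$ we get $e_R>0$, together with the Landau bound on the ratio of cutoff to mass:
$$\log m_R^{-1}\le\frac{6\pi^2}{Ne_R^2}\big(1+Ce_R^{1/75}\big).$$

A continuum limit at lattice spacing $a\to0$ has $m_R\to0$, and physical distances correspond to $s$ of order $1/a$. Then $\tau\to\infty$, however the bare parameters are varied within the range of the theorem. So the charge tends to zero at every physical distance, and the normalized field strength converges in moments to the free one.

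## 3 proof of theorem 1

For $k=0$ the representation holds with $K_0(X)=0$ for $X\neq\emptyset$, and we take $\alpha_0=\beta_0/2$. We now pass from $k$ to $k+1$. The index $k$ is dropped and a prime denotes level $k+1$. The two lattices are called fine and coarse.

A step is *ordinary* if $k<k_*$, *heavy* if $k=k_*$, and *bosonic* if $k>k_*$. We assume
$$|||K|||\le\varepsilon^{19},\qquad\tfrac12\beta\le\alpha\le\beta-1,\qquad\beta\le(2b\log L)\,t,\qquad\beta\ge t/2\ \text{ if }k\le k_*.\tag{9}$$
Let $\kappa_0=\varepsilon^{20}$ if $k\le k_*$ and $\kappa_0=t^{-3}$ otherwise, and let $\kappa=|||K|||+\kappa_0$. The main task is to show
$$|||K'|||\le\tfrac12|||K|||+CM^c\kappa_0.\tag{10}$$

### 3.1 gauge field translation

Introduce an auxiliary field $\Phi$, consisting of a coarse one-form and a fine zero-form, and multiply by the constant $\int e^{-\|\Phi\|^2/2}d\Phi$. The new variables are a coarse exact two-form $F'=dA'$ and a fluctuation field $\xi=(\xi_1,\xi_0)$, consisting of a fine one-form and a coarse zero-form. With the operators of appendix A put
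$$A=H^RA'+\zeta,\qquad\zeta=\beta^{-1/2}\Gamma^R\xi_1,\qquad\Phi=\Phi^R(\beta^{1/2}F',\xi).\tag{11}$$
If $A'$ has mean $\theta/\ell_{k+1}$ then $A$ has mean $\theta/\ell_k$. By (A2),
$$\tfrac\beta2\|T^RF\|^2+\tfrac12\|\Phi\|^2=\tfrac\beta2\|T'^RF'\|^2+\tfrac12\|\xi\|^2-U_1,\tag{12}$$
where $U_1$ is a quadratic form in $(\beta^{1/2}F',\xi)$ with a tiny kernel of range $CR$.

It follows that the map $(F',\xi)\mapsto(F,\Phi)$ is injective. If the two lattices have $n$ and $n'$ sites, both spaces have dimension $4n+4n'-3$. So (11) is a change of variables with constant Jacobian.

### 3.2 fermion translation

In a bosonic step this section is omitted. Let $[x]$ be the coarse site nearest to the fine site $x$. Let $A'(y,y')$ be the line integral from $y$ to $y'$, averaged over the 24 rectilinear paths. Define
$$\omega(x)=\sum_yH^R(x,y)A'([x],y),\qquad\psi=L^{1/2}e^{-i\omega}\phi,\qquad\bar\psi=L^{1/2}\bar\phi\,e^{i\omega}.\tag{13}$$
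A coarse gauge transformation $\chi'$ induces the fine one $H^R\chi'$, and $\phi(x)$ then transforms with $\chi'([x])$. So we can regard $\phi$ as a field on the coarse lattice with $L^4$ times as many components.

Let $y>0$ be a wave function renormalization, to be chosen. Multiply by the constant
$$\int D\psi'\exp\big(-\langle y\bar\psi'-\bar\phi\,\bar Q^R,\ y\psi'-Q^R\phi\rangle\big)$$
and change variables from $\phi$ to $\eta$ by
$$\phi=y\,\mathcal H^R\psi'+(E_1^R)^{n_0}E_2^R\,\eta,\qquad\bar\phi=y\,\bar\psi'\bar{\mathcal H}^R+\bar\eta\,E_2^R(E_1^R)^{n_0}.\tag{14}$$
These are the covariant operators of appendix B, evaluated at $A'$. They have range $CR$. For all $A'$ in the tube, however large the field strength, the kernels $E_i^R-1$ have a fixed majorant with row sums at most $\frac12$. So (14) is invertible. Its Jacobian is $e^{U_3}$, where
$$U_3=-2N\big(n_0\operatorname{tr}\log E_1^R+\operatorname{tr}\log E_2^R\big)$$
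and the logarithms are defined by their power series. In a heavy step there is no $\psi'$, and $Q,\bar Q,\mathcal H,\bar{\mathcal H}$ are zero.

Define $U_2$ by
$$\langle\bar\psi,D^R(A;m)\psi\rangle+\langle y\bar\psi'-\bar\phi\bar Q^R,y\psi'-Q^R\phi\rangle=y^2\langle\bar\psi',D'^R(A';Lm)\psi'\rangle+\langle\bar\eta,\eta\rangle-U_2 .$$
Then $U_2$ is bilinear in $(\psi',\eta)$, with a covariant kernel of range $CR$. By (B2), at $\zeta=0$ the Taylor polynomial of degree two of this kernel in $A'$ is tiny.

Finally, for $\beta'=\beta+\delta\beta$ and $m'$ to be chosen, define the counterterm
$$U_4=\tfrac12\delta\beta\|T'^RF'\|^2+\big\langle\bar\psi',\big(D'^R(A';m')-y^2D'^R(A';Lm)\big)\psi'\big\rangle .$$
Up to a constant we now have the new density
$$\rho'=\exp\Big(-\tfrac{\beta'}2\|T'^RF'\|^2-\langle\bar\psi',D'^R(A';m')\psi'\rangle\Big)\ \mathbb E\Big[e^{U_1+U_2+U_3+U_4}\sum_XK(X;A,\psi)\Big].\tag{15}$$
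Here $\mathbb E$ is the Gaussian integral over $\xi,\eta$ with identity covariance.

In norms we give $\eta$ the weight one, so that the $\eta$ integral is a contraction. By lemmas 8 and 9, throughout the tube the expressions substituted for the fine fields satisfy
$$\|\psi(x)\|,\ \|\bar\psi(x)\|\le O(1)L^{-3/2}\varepsilon^{-1}.\tag{16}$$
The part containing $\eta$ has norm at most $C$. Also $H^R\mathbb B'\subset O(1)L^{-1}\mathbb B$. Write $\|\cdot\|_{A',\xi}$ for the norm at level $k+1$ with $\xi$ held fixed. We conclude that
$$\|K(X;A,\psi)\|_{A',\xi}\le\|K(X)\|\,w(X,F).\tag{17}$$

### 3.3 extraction

For a fine polymer $X$ let $\bar X$ be the union of the coarse blocks which meet it. If $X$ is small then so is $\bar X$. Let $\tilde K(X)$ be $K(X;A,\psi)$ at $\xi=\eta=0$ and $y=1$, regarded as a function of the coarse fields in $\bar X^+$. In the next lemma the coarse seminorms may be computed with any $\beta'$ within a factor two of $\beta$.

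**Lemma 1.** *For small $X$,*
$$[\tilde K(X)]\le O(1)L^{-5}[K(X)]+C[K(X)]_0,\qquad[\tilde K(X)]_0\le C[K(X)]_0+t^{-5}[K(X)].$$

**Proof.** The map $F'\mapsto F$ has an interpolating kernel with prefactor $L^{-2}$, in the sense of appendix A. At $A'=0$ the map $\psi'\mapsto\psi$ has one with prefactor $L^{-3/2}$. Up to tiny errors, these maps send constants to constants and affine functions to affine functions. This gives the second bound.

Now take coarse test fields satisfying (4). To estimate an $i$-th difference of the image, first subtract the Taylor polynomial of degree $i-1$ and then use (A4). This gives
$$|\nabla^iF|\le O(1)L^{-2-i}hM^{-i},\qquad|\nabla^if|\le O(1)L^{-3/2-i}\varepsilon^{-1}M^{-i}.$$
Expand around a point of the box containing $X^+$, which has side at most $17M$. Then $F=F_0+F_1$ and $f=f_0+f_1+f_2$, with $F_0,f_0$ constant and $f_1$ affine. In the sense of (4), $F_i$ has size $O(1)L^{-2-i}$ and $f_i$ has size $O(1)L^{-3/2-i}$. Every term in $K^\gamma$ or $K^\psi$ which is not local data therefore carries a factor $L^{-5}$ or smaller. ∎

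A *local polynomial* $V(x)$ is a linear combination of
$$1,\qquad\hat F_{\mu\nu}\hat F_{\rho\sigma},\qquad\bar\psi'\mathsf M\psi',\qquad\bar\psi'\mathsf M\nabla_\mu\psi',\qquad(\nabla_\mu\bar\psi')\mathsf M\psi'.$$
Here $\mathsf M$ is a spin matrix and $\nabla_\mu$ is the symmetric covariant difference. The field $\hat F_{\mu\nu}(x)$ is the average of $h\sin(F'/h)$ over the four $\mu\nu$ plaquettes at $x$. The sine makes local polynomials bounded in the tube.

Put $V(Y)=\sum_{x\in Y}V(x)$. For small $Y$, the map from $V$ to the local data of $V(Y)$ is triangular and bijective onto flavor invariant data. The supremum of the norm of $V(x)$ over the tube is $\lesssim[V(Y)]_0$.

For each small $Y$ let $V_Y$ be the local polynomial for which
$$V_Y(Y)+\sum_{X\text{ small},\ \bar X=Y}\tilde K(X)\quad\text{has zero local data.}\tag{18}$$
The sum $\bar V=\sum_{Y\supset B}V_Y$ is independent of the block $B$ and is symmetric. Reflections and permutations of the axes, together with charge conjugation, give
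$$\bar V=c_0+\tfrac12c_1\sum_{\mu<\nu}\hat F_{\mu\nu}^2+c_2\bar\psi'\psi'+\tfrac12c_3\sum_\mu\big(\bar\psi'\gamma_\mu\nabla_\mu\psi'-(\nabla_\mu\bar\psi')\gamma_\mu\psi'\big).$$
Complex conjugation shows that the $c_i$ are real. By lemma 1,
$$|c_1|h^2+(|c_2|+|c_3|)\varepsilon^{-2}\lesssim[K]_0+t^{-5}.\tag{19}$$

Let $b_k=N\mathsf b(\mathcal N)$ be the one loop coefficient of this step, defined in appendix B. In a bosonic step $b_k=0$. We choose
$$\delta\beta=b_k+c_1,\qquad\alpha'=\alpha+(\delta\beta)_++t^{-3}\beta .\tag{20}$$
In an ordinary step we choose $m'$ and $y$ so that the symbol of $D'(0;m')-y^2D'(0;Lm)$ is $c_2+ic_3\gamma\cdot p+O(p^2)$. By (B3) this means
$$\frac{m'}{1+\mathsf cm'}-\frac{y^2Lm}{1+\mathsf cLm}=c_2,\qquad\frac1{(1+\mathsf cm')^2}-\frac{y^2}{(1+\mathsf cLm)^2}=c_3,$$
with $1\le\mathsf c\le2$. Since $Lm$ is small, the implicit function theorem gives a solution with
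$$|m'-Lm|+|y-1|\le O(1)(|c_2|+|c_3|)\le\varepsilon^{20}.\tag{21}$$
Note also that $|\delta\beta|h^2\lesssim[K]_0+\kappa_0$, and hence $|\delta\beta|/\beta\le t^{-1/2}$.

### 3.4 localization

We write the exponent in (15), up to a constant, as $\sum_YU(Y)$ with $Y$ a connected coarse polymer.

The forms $U_1,U_2,U_4$ are divided among single blocks. Each bond or plaquette is shared equally among its vertices, and each bilinear term is shared equally between its two arguments.

For $U_3$ we expand $\operatorname{tr}\log E_i^R$ in closed paths, and subtract from each term its value at $A'=0$. A path with $j\le R/10$ steps is assigned to the block of its base point. This defines $U_3(B)$. A longer path is assigned to the union $Y$ of the blocks it visits, so that $|Y|\le O(1)j/R$. The paths of length $j$ through a given site have total weight at most $C2^{-j}$. So the long paths contribute at most $e^{-R/C}$ per block, even after multiplication by $(C/\varepsilon)^{|Y|}$.

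Finally we add $V_Y(Y)$ to $U(Y)$ for each small $Y$, and subtract $(\bar V-c_0)(B)$ from $U(B)$ for each block. This changes the total by a constant.

Now $U(Y)$ is gauge invariant, symmetric, and localized in $Y^+$. We claim that
$$\big[\,U_3(B)+U_4(B)-(\bar V-c_0)(B)\,\big]_0\lesssim t^{-4}.\tag{22}$$
For the fermion terms this is the choice of $m'$ and $y$. For the gauge field, (B2) shows that the Hessian of $U_3$ at $A'=0$ differs from that of $N\log\det\mathcal N$ by a tiny kernel. The quadratic part of the short paths based at one site is gauge invariant, so it is a form in $F'$. Its value at constant $F'$ is the long wavelength limit which defines $\mathsf b$. By symmetry that value is $-\frac12b_k\sum_{\mu<\nu}F_{\mu\nu}'^2$, up to a tiny error. Since $T'=1$ on constants, (22) follows from (20).

To state the bounds, let $\Lambda=\varepsilon^{-1}/C_1$, where the constant $C_1\ge1$ is at least twice the $\ell^1$ operator norm of $(d\Gamma^R)^*$. For real fields put
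$$\sigma(Y)=\sum_{Y^+}\big(|F'|/\lambda'-2\big)_++\sum_{Y^+}\big(|\xi|/\Lambda-2\big)_+,$$
$$q(B)=2t^{-5}\sum_{B^+}(\beta F'^2+\xi^2)+\tfrac12(\delta\beta)_+\|T'^RF'\|_B^2 .$$
Put $q(Y)=0$ if $Y$ is not a single block.

**Lemma 2.** *There are numbers $u(Y)$ such that, for $0\le a\le1$,*
$$\|U(Y)\|_{A',\xi}\le u(Y)(1+\sigma(Y))^2,\qquad\|e^{aU(Y)}\|_{A',\xi}\le\exp\big(u(Y)(1+\sigma(Y))+q(Y)\big),$$
*and, for any fixed $C$,*
$$\sup_B\sum_{Y\supset B}C^{|Y|}\nu'(Y)u(Y)\lesssim[K]_0+\kappa_0 .$$
*The contributions of $U_1$, $U_2$ and the long paths to this sum are $\lesssim\varepsilon\kappa_0$.*

**Proof.** We treat the pieces separately. The long paths were estimated above, and the local polynomials are bounded by lemma 1. On $B^+$ we have $|F'|,|\zeta|\lesssim\lambda(1+\sigma)$.

For complex $F'$ we have $|U_1(B)|\le t^{-5}\sum_{B^+}(\beta|F'|^2+\xi^2)$. Since $\beta h^2=\varepsilon^{-30}$, this gives both bounds with $u\lesssim t^{-4}$, using the first term of $q$.

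The kernel of $U_2$ and the function $U_3(B)$ are analytic and $\lesssim1$ for $|\operatorname{Im}A'|,|\operatorname{Im}\zeta|\le M^{-2}/C$. After a real gauge transformation, $|A'+\dot A'|\lesssim x:=h+\max_{B^+}|F'|$ on the box $B^+$. The linear term of $U_3(B)$ vanishes by charge conjugation. Cauchy estimates now give
$$\|U_2(B)\|\lesssim\varepsilon^{-2}\min\big(1,\ t^{-5}+x^3+\max|\zeta|\big)\lesssim\varepsilon^{22}(1+\sigma),$$
$$|U_3(B)|\lesssim\min(1,x^2)\lesssim\varepsilon^{20}(1+\sigma).$$

The fermion part of $U_4(B)$ is $\lesssim\varepsilon^{-2}(|c_2|+|c_3|)$ everywhere, by (21) and lemma 9. The gauge field part is $\lesssim|\delta\beta|h^2(1+\sigma)^2$. Its real part is at most
$$\tfrac12(\delta\beta)_+\|T'^RF'\|_B^2+CM^c|\delta\beta|h^2(1+\sigma).\qquad∎$$

### 3.5 large fields

**Lemma 3.** *For $0\le\lambda_1<\lambda_2$, with all sums over $X^+$,*
$$\mathcal E_{\lambda_1}\ge\mathcal E_{\lambda_2}+C^{-1}(\lambda_2-\lambda_1)\sum(|F|-\lambda_2)_+,\tag{23}$$
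$$\sum(|F|-\lambda_2)_+^2\le C\mathcal E_{\lambda_2},\qquad\tfrac12\|T^RF\|_X^2\le(1+t^{-4})\mathcal E_{\lambda_2}+C\lambda_2\sum|F|.\tag{24}$$

**Proof.** Let $f$ be the maximizer in (3) for $\lambda_2$. Using it as a trial function for $\lambda_1$ gives $\mathcal E_{\lambda_1}\ge\mathcal E_{\lambda_2}+(\lambda_2-\lambda_1)\|f\|_1$. Varying $f$ at one plaquette shows that $|F-Sf|\le\lambda_2$ on $X^+$. Hence $\sum(|F|-\lambda_2)_+\le\|Sf\|_1\le C\|f\|_1$, which proves (23).

The first bound in (24) follows from $S\le C$. For the second, let $g=T^RF$ on the plaquettes meeting $X$ and $g=0$ elsewhere. Use the trial function $f=(1+t^{-4})^{-1}T^Rg$ and the bound $T^RST^R\le1+t^{-4}$. ∎

The next lemma is the key estimate. For later use we allow a complex source $g$ for $\xi$. Let $\mu_g$ be the measure on the variables $\xi$ in $Y^+$ which has density $e^{\langle g,\xi\rangle-\frac12\langle g,g\rangle}$ relative to the standard Gaussian.

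**Lemma 4.** *Let $Y$ be a coarse polymer, let $X\subset Y$ be a fine polymer, and let $\|g\|_1\le2$. With $F$ given by (11),*
$$\int w(X,F)\exp\Big(\sum_{B\subset Y}q(B)+2\varepsilon^{-1}\sigma(Y)\Big)\,d|\mu_g|(\xi)\le O(1)^{|Y|}\,w'(Y,F').$$

**Proof.** Put $\mathcal E'=\mathcal E'_{2\lambda'}(Y,F')$ and $G=\frac12\sum_{Y^+}(|\xi|-\Lambda)_+^2$.

Let $f$ be supported in $X^+$. Then $f'=(H^R)^*f$ and $f''=(d\Gamma^R)^*f$ are supported in $Y^+$, and
$$\langle f,F\rangle=\langle f',F'\rangle+\beta^{-1/2}\langle f'',\xi_1\rangle .$$
By (A4), $\|f'\|_1\le O(1)L^{-2}\|f\|_1$. Together with the definition of $\Lambda$ and with (A3), this gives
$$\lambda\|f\|_1\ge2\lambda'\|f'\|_1+\Lambda\beta^{-1/2}\|f''\|_1,\qquad(1+t^{-4})\langle f,Sf\rangle\ge\langle f',S'f'\rangle+\|f''\|^2 .$$
Insert these in (3) and maximize over $f'$ and $f''$ independently. We obtain
$$\mathcal E_\lambda(X,F)\le(1+t^{-4})\big(\mathcal E'+G/\beta\big).\tag{25}$$

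Next, by (24) and $|\delta\beta|\lambda^2\le\varepsilon$,
$$\sum_{B\subset Y}q(B)\le\big((\delta\beta)_++Ct^{-4}\beta\big)\mathcal E'+Ct^{-4}G+|Y|+\sigma(Y).$$
By (9) we have $\alpha/\beta\le1-1/(Ct)$. With the definition (20) of $\alpha'$, the logarithm of the integrand is therefore at most
$$\alpha'\mathcal E'+G+3\varepsilon^{-1}\sigma(Y)+|Y| .$$

Since $\alpha'\lambda'^2\ge\varepsilon^{-2}/4$, the bound (23) gives
$$\alpha'\mathcal E'+3\varepsilon^{-1}\sum_{Y^+}(|F'|/\lambda'-2)_+\le\alpha'\mathcal E'_{\lambda'}(Y,F')=\log w'(Y,F').$$

What remains is a product of one dimensional integrals. The region $|\xi|\le\Lambda$ contributes at most $e^{O(1)|g|}$ to each. For $|\xi|>\Lambda$ we have $-\frac12\xi^2+\frac12(|\xi|-\Lambda)^2\le-\frac12\Lambda|\xi|$. The other terms in the exponent are at most $C|\xi|$, so this region contributes at most $e^{-\Lambda^2/5}$. There are at most $CM^4|Y|$ variables, and the result follows. ∎

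### 3.6 reblocking

In (15) write $e^{\sum U(Y)}=\prod_Y\big(1+(e^{U(Y)}-1)\big)$ and expand. The result is a sum of products of *items*. An item is either a factor $K(X)$ with $X$ connected, attached to $\bar X$, or a factor $e^{U(Y)}-1$, attached to $Y$. The items in a product are distinct, and its fine polymers do not touch.

For connected $Y$ define $K'(Y)$ to be the expectation of the sum of all products whose attached polymers have union $Y$. The expectation is ultralocal, so it factors over polymers which do not touch. Thus (15) has the form (2), and $K'$ has the required locality and symmetry. It is analytic in the tube by the bounds below. By induction $K'(Y)$ is independent of $\ell$ when $Y$ lies in a box of less than half the side of the torus. Hence so are the running parameters.

By lemma 2, and since $(1+\sigma)^2\le O(1)a^{-2}e^{a\sigma}$ for $0<a\le 1$,
$$\|e^{U(Y)}-1\|_{A',\xi}\le O(1)^{|Y|}u(Y)\exp\big(a_0^{|Y|}\sigma(Y)+q(Y)\big).$$
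Here $a_0$ is an absolute constant, so small that $\sum_{Y^+\ni x}a_0^{|Y|}\le1$. The same bound holds for $e^{U}-1-U$ with $u^2$ in place of $u$.

Assign to an item the size $c_i=\|K(X)\|$ or $c_i=O(1)^{|Y|}u(Y)$. By (17), the additivity of $\mathcal E$, and lemma 4, a product of items with union $Y$ satisfies
$$\Big\|\mathbb E\prod_i(\text{item}_i)\Big\|\le O(1)^{|Y|}\prod_ic_i .\tag{26}$$

Call a contribution to $K'$ *negligible* if its norm $\|\cdot\|$ is $\lesssim\varepsilon\kappa$. Its full norm is then $\lesssim\varepsilon^{1/2}\kappa$.

*Large polymers are negligible.* A connected set of at most $L$ fine blocks meets at most $16$ coarse blocks. Cutting a tour around a spanning tree into pieces of length $L$ gives $|\bar X|\le16\lceil2|X|/L\rceil$ for any connected $X$. So for $|X|>16$ and $L$ large we have $\max(|\bar X|,16)\le\frac{16}{17}|X|$. Therefore
$$O(1)^{|\bar X|}\nu'(\bar X)\le\big(O(1)\varepsilon^{1/17}\big)^{|X|}\nu(X)\le O(1)\,\varepsilon\,\nu(X).$$

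*Products of two or more items are negligible.* The weight $\varepsilon'^{-16}\nu'(Y)=\varepsilon'^{-\max(|Y|,16)}$ is submultiplicative under unions. If $Y_i$ is the polymer attached to item $i$, then
$$\Sigma:=\sup_B\sum_{i:\,Y_i\supset B}O(1)^{|Y_i|}\varepsilon'^{-16}\nu'(Y_i)\,c_i\lesssim\varepsilon^{-16}\kappa\lesssim\varepsilon^3 .$$
Choose a spanning tree for each connected family of items, and sum over the items starting from the leaves. At most $3^4|Y_i|$ blocks touch $Y_i$, so the descendants of item $i$ contribute at most $e^{|Y_i|}$. The families with at least two items therefore have total norm at most $O(1)\varepsilon^{16}\Sigma^2\lesssim\varepsilon^3\kappa$.

Thus
$$K'(Y)=\sum_{X\text{ small},\ \bar X=Y}\mathbb EK(X)+\mathbb EU(Y)+\text{negligible terms}.\tag{27}$$

### 3.7 scaling

**Lemma 5.** *Let $X$ be small and let $K(X)$ be gauge invariant. Then*
$$\|\mathbb EK(X)-K^0\|\le O(1)L^{-2}\|K(X)\|.\tag{28}$$
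*This also holds with a source $\|g\|_1\le2$. If $K(X)$ is also invariant under charge conjugation, then*
$$\|\mathbb EK(X)\|\le O(1)L^{-5}\|K(X)\|+CM^{12}[K(X)],\qquad[\mathbb EK(X)-\tilde K(X)]\lesssim\varepsilon\|K(X)\|.\tag{29}$$

**Proof.** The indicator of $\sigma(\bar X)>1$ is at most $e^{(\sigma-1)/\varepsilon}$. By (17) and lemma 4, this region contributes at most $O(1)e^{-1/\varepsilon}\|K(X)\|$ to the norms. So assume $\sigma(\bar X)\le1$.

Let $\square$ be the box containing $X^+$, enlarged by $M$ fine units. The field on $\square$ depends only on $A'$ and $\xi$ in $\bar X^+$. Hence the real field $H^RA'+\zeta$ has field strength $\lesssim\lambda$ on $\square$. After a real gauge transformation the field itself is $\lesssim\lambda$, which is much less than $h/L^2$. Adding $H^R\dot A'$ gives a total field with
$$|A|\le O(1)L^{-1}Mh,\qquad|dA|\le O(1)L^{-2}h\qquad\text{on }\square .$$

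In an axial gauge on $\square$ we can write $A=A^\flat+d\chi$, with $|A^\flat|\le O(1)L^{-2}Mh$ and $|\chi|\lesssim h$. Multiply $A$ and $A^\flat$ by a cutoff which equals one on $X^+$, vanishes outside $\square$, and has gradient $O(1)/M$. Then $A^\flat\in O(1)L^{-2}\mathbb B$, and the segment from $A$ to $A^\flat$ lies in $\mathbb B$. Gauge invariance continues analytically along this segment, so
$$K(X;A,\psi)=K(X;A^\flat,e^{i\chi}\psi).$$
When fermions are present $|e^{\pm i\chi}|\le2$, and (16) is preserved.

Expand the right side in powers of its arguments. By Cauchy estimates, the term of degree $i$ in $A^\flat$ and $2j$ in the fermions has norm at most
$$\big(O(1)L^{-2}\big)^i\big(O(1)L^{-3}\big)^j\|K(X)\| .$$
This proves (28).

With charge conjugation the term $(i,j)=(1,0)$ vanishes. The only other terms with $2i+3j<5$ are $K^0$, $K^\gamma$ and $K^\psi$. Directly from (4), $|K^\gamma(A^\flat)|\le O(1)M^2[K(X)]$. Testing with delta functions shows that each of the $O(1)M^8$ entries of $K^\psi$ is at most $O(1)M^4\varepsilon^2[K(X)]$. This proves the first bound in (29).

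For the second bound it is enough to take the real base point $A'=0$. The fluctuation $\zeta$ moves the gauge field by a relative amount $\lesssim\lambda/h$ in $\mathbb B$. The fluctuation $\eta$ and the factor $y$ move the fermion fields by a relative amount at most $C\varepsilon$. Both arguments stay within half the radius, so a Cauchy estimate applies. ∎

We can now prove (10). A coarse block contains at most $(3L)^4$ fine blocks. So (27) and lemmas 1, 2 and 5 give
$$\|K'\|+M^{13}[K']\le\frac{O(1)}L\big(\|K\|+M^{13}[K]\big)+CM^{12}[K]+CM^c\big([K]_0+\kappa_0+\varepsilon\kappa\big).$$
In the local data of (27) the leading terms cancel, by (18) and (22). With (29) and the last statement of lemma 2, this leaves
$$[K']_0\lesssim\varepsilon\kappa .$$
Now use $M^{12}[K]\le M^{-1}|||K|||$ and $[K]_0\le\varepsilon^{1/2}|||K|||$. For $L$ large and then $e$ small, (10) follows.

### 3.8 the flow

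Suppose that (9) holds up to step $k$. Iterating (10) gives $|||K_j|||\lesssim\varepsilon_j^{20}$ for $j\le k+1$.

In an ordinary step, (19) then gives $|c_1|\lesssim\varepsilon^{1/2}$. By lemma 10,
$$|\beta_{j+1}-\beta_j-b\log L|\le C(|m_j|+2^{-j})+t_j^{-1/150}.\tag{30}$$
For $j\le i\le k_*$, solving (21) backwards from step $i$ gives $|m_j|\le2Lm_*L^{j-i}+\varepsilon_j^{20}$. So summing (30) proves part 3. It also shows that $\beta_{j+1}-\beta_j$ is bounded, and is negative for at most $C$ ordinary steps.

The heavy step changes $\beta$ by at most $C$. In the bosonic steps (10) gives $|||K_j|||\lesssim2^{-(j-k_*)}\varepsilon_{k_*}^{20}+t_j^{-3}$. By (19),
$$|\beta_{j+1}/\beta_j-1|\lesssim\varepsilon_j^{30}\big(\varepsilon_j^{1/2}|||K_j|||+t_j^{-5}\big).$$
These bounds sum to at most $C/t_{k_*}$, which proves part 4.

Finally, by (20),
$$\alpha_{k+1}\ge\tfrac12\beta_{k+1},\qquad\beta_{k+1}-\alpha_{k+1}=\tfrac12e^{-2}-\sum_{j\le k}\big((\beta_j-\beta_{j+1})_++t_j^{-3}\beta_j\big)\ge\tfrac12e^{-2}-C .$$
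So (9) holds at step $k+1$.

The number $m_{k+1}$ is determined by finitely many finite dimensional integrals whose integrands are continuous in $m$. The spare factor $e^{\sigma/\varepsilon}$ in lemma 4 makes them uniformly integrable. Hence $m_{k+1}$ is continuous, and theorem 1 is proved. ∎

## 4 Convergence

### 4.1 sources

Let $Z_k(f,K)$ be the integral of $e^{\langle f,F\rangle}\rho_k$ with polymer function $K$. Under (11),
$$\langle f,F\rangle=\langle f',F'\rangle+\langle g,\xi_1\rangle,\qquad f'=(H^R)^*f,\qquad g=\beta^{-1/2}(d\Gamma^R)^*f .\tag{31}$$
The source produces a perturbation $\Delta$ of $K$ which is gauge invariant but not symmetric. We measure it by $\|\Delta\|_1=\sum_X\nu(X)\|\Delta(X)\|$, summed over all connected $X$.

**Lemma 6.** *Let $\|\Delta\|_1\le\varepsilon^{19}$ and $\|g\|_1\le1$. Then*
$$\frac{Z_k(f,K+\Delta)}{Z_k(0,K)}=\exp\Big(\tfrac12\langle g,g\rangle+\sum_{X\text{ small}}\Delta(X;0,0)\Big)\frac{Z_{k+1}(f',K'+\Delta')}{Z_{k+1}(0,K')}$$
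*whenever the denominators are nonzero, and*
$$\|\Delta'\|_1\le\tfrac12\|\Delta\|_1+CM^c\varepsilon^{20}\|g\|_1 .$$

**Proof.** Repeat the step with the same functions $U(Y)$ and with the product measure $\mu_g$. For each small $X$, take the factor $e^{\Delta(X;0,0)}$ outside and compensate with a new item $e^{-\Delta(X;0,0)}-1$ attached to $\bar X$. This gives the identity.

First let $\Delta=0$. By lemma 4, each term of $K'(Y)$ is analytic in $g|_{Y^+}$ in the $\ell^1$ ball of radius two, and obeys (26) there. So it changes by at most $O(1)\|g\|_{\ell^1(Y^+)}$ times its bound. The weighted sum over $Y$ is $\lesssim\kappa\|g\|_1$.

Now consider the terms which contain $\Delta$. Root the tree of section 3.6 at an item containing $\Delta$. Then the large polymers and the nonlinear terms contribute $\lesssim\varepsilon\|\Delta\|_1$. The remaining terms are $\mathbb E\Delta(X)-\Delta(X;0,0)$ with $X$ small, and by (28) they contribute $O(1)L^{-2}\|\Delta\|_1$. There is no factor $L^4$ in this norm. ∎

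### 4.2 the last step

Let $n$ be the largest $k$ with $\ell_k\ge81M_k$. Then $\ell_n\le CM_n$, and $t_n$ is comparable to $e^{-2}+\log\ell$. Let $\mathcal C_k$ be the covariance of the weight $e^{-\|T_kF\|^2/2}$ on exact forms, so that $\mathcal C_0=\mathcal P$. Put
$$\mathcal D(\theta)=\det D_n(\theta/\ell_n;m_n)^N\quad\text{if }n\le k_*,\qquad\mathcal D(\theta)=1\quad\text{otherwise}.$$
Here $D_n$ at a constant field means the operator whose symbol (B3) is shifted by that field.

**Lemma 7.** *At level $n$ let $\|\Delta\|_1\le\varepsilon^{19}$ and $\|f\|\le C\beta^{1/2}$. Then*
$$\frac{Z_n(f,K+\Delta)}{\int e^{-\beta\|T^RF\|^2/2}dF}=\mathcal D(\theta)\Big(e^{\langle f,\mathcal C_nf\rangle/2\beta}+\vartheta\Big),\qquad|\vartheta|\le t^{-1/3}.$$

**Proof.** There are at most $C$ blocks. So the polymer sum is $1$ plus a term of norm at most $C\varepsilon^{19}w$, where $w$ is the regulator of the whole torus.

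Suppose first that $|F|\le3\lambda$ everywhere. We can choose $A$ with $|A-\theta/\ell_n|\lesssim\lambda$. Since $\theta_4=\pi$, all shifted momenta have length at least $\pi/\ell_n$. By (B3), $D_n^R(A)$ then has an inverse of norm $\lesssim1$. Its determinant to the power $N$ is $\mathcal D(\theta)$ with relative error $\lesssim\lambda$. The normalized fermion integral of a monomial of degree $2j$ is at most $(CM^c)^j\le\varepsilon^{-2j}$. Hence the fermion integral is $\mathcal D(\theta)(1+\vartheta')$ with $|\vartheta'|\le C\varepsilon^{19}w$. For arbitrary $F$ it is at most $\exp(CM^c)\,w\,|\mathcal D(\theta)|$.

If $|F|\le\lambda$ everywhere then $w=1$. In general, $\alpha\le\beta-1$ gives $\alpha\mathcal E_0\le\frac12\beta\|T^RF\|^2$. Applying (23) with thresholds $0$ and $\lambda/2$, and using $\mathcal E_\lambda\le\mathcal E_{\lambda/2}$, we get
$$w\,e^{-\beta\|T^RF\|^2/2}\le\exp\Big(-C^{-1}\varepsilon^{-2}\sum\big(|F|/\lambda-\tfrac12\big)_+\Big).$$
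Also $|\langle f,F\rangle|\le C\varepsilon^{-1}\sum|F|/\lambda$, and there are at most $CM^4$ variables. So the region where some $|F|>\lambda$ contributes at most $\exp(-\varepsilon^{-2}/C)$. Finally, replacing $T^R$ by $T$ changes the Gaussian covariance by a tiny amount. ∎

In particular $Z(\theta,0)\ne0$.

### 4.3 the charge

*Proof of theorem 2.*

**Part 1.** By theorem 1, if $|m_k|\ge m_*$ then the flow exits at step $k$ or $k+1$ with the sign of $m_k$. By continuity, the bare masses which exit upward and those which exit downward form disjoint open subsets of $[-m_*,m_*]$. They contain $m_*$ and $-m_*$ respectively.

Let $m_c$ be the largest mass which does not exit upward. Then $k_*=\infty$ at $m_c$, every larger mass exits upward, and $k_*\to\infty$ as $m\downarrow m_c$. Define $m_R=L^{-k_*}m_{k_*}$ for $m>m_c$, and $m_R=0$ at $m_c$.

**Part 2.** Define $e(s)^{-2}=\beta_j$ with $j=\lfloor\log_Ls\rfloor$. The number $\min(j,k_*)\log L$ differs from $\log\min(s,m_R^{-1})$ by at most $C$. So (6) and the existence of $e_R$ follow from parts 3 and 4 of theorem 1.

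**Part 3.** Let $f_0=f$, $f_{k+1}=(H^R)^*f_k$, and $\hat g_k=(d\Gamma^R)^*f_k$.

The $k$-th power of $H$ is given by (A1) with $L^k$ in place of $L$. So $(H^*)^k$ has norm $O(1)L^{-2k}$ on $\ell^1$ and $O(1)$ on $\ell^2$. The truncation errors $Ct_k^{-6}$ are summable, and expanding in them gives the same bounds for the product of the truncated operators. A unit translation at level $k$ is a translation by $L^k$ at level zero. Hence $f_k/C$ satisfies (5) with $s/L^k$ in place of $s$, for every $k$. Since $\Gamma^R$ contains four differences,
$$\|\hat g_k\|_1\le CL^{-2|k-j|},\qquad\|f_k\|\,\|\nabla f_k\|\le CL^{-|k-j|}.\tag{32}$$

The truncations change $f_{k+1}$ and $\hat g_k$ by at most $Ct_k^{-6}\|\nabla f_k\|$ in $\ell^2$. So iterating (A3) gives
$$\Big|\langle f,\mathcal Pf\rangle-\sum_{k<n}\|\hat g_k\|^2-\langle f_n,\mathcal C_nf_n\rangle\Big|\le Ct_j^{-6}.\tag{33}$$
Here and below we use $t_j/t_k\le1+|k-j|$. By part 1 of theorem 1 we also have
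$$|\beta_j/\beta_k-1|\le C\,2^{|k-j|}\,t_j^{-1/2}.\tag{34}$$

Apply lemma 6 repeatedly to the source $z\beta_j^{1/2}f$, starting with $\Delta_0=0$. Then $g_k=z(\beta_j/\beta_k)^{1/2}\hat g_k$, so $\|g_k\|_1\le2^{-|k-j|}$ for small $|z|$. By induction $\|\Delta_k\|_1\le\varepsilon_k^{19}$, and
$$\sum_k\|\Delta_k\|_1\le C\varepsilon_j^{19}\le Ct_j^{-1/3}.$$
With lemma 7, the ratio in (7) differs by at most $Ct_j^{-1/3}$ from
$$\exp\frac{z^2}2\Big(\sum_{k<n}\frac{\beta_j}{\beta_k}\|\hat g_k\|^2+\frac{\beta_j}{\beta_n}\langle f_n,\mathcal C_nf_n\rangle\Big).$$

By (32) and (34) we may replace the ratios $\beta_j/\beta_k$ in the sum by one. The same holds for the last term when $j\le n$, since then $\|f_n\|\le CL^{-2(n-j)}$. When $j>n$ we have $j-n\le C\log t_n$, so that $|\beta_j/\beta_n-1|\le t_j^{-1/3}$. Now (33) gives (7).

If $f$ has finite support, then for each $k$ the exponent in lemma 6 is independent of $\theta$, and of $\ell$ once $\ell$ is large. These exponents decay geometrically in $k$, uniformly in $\ell$, and the last ratio tends to one. So the infinite volume limit exists.

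**Part 4.** By lemma 7 the left side of (8) is $\mathcal D(\theta)/\mathcal D(\theta')$, up to the stated error. If $n\le k_*$ then $|m_n-L^nm_R|\le\varepsilon_n^{20}$. So we may replace $m_n$ by $L^nm_R$ in $\mathcal D$, with relative error $\lesssim\varepsilon_n^{20}$.

Now apply the free transformations of appendix B to $D(\theta/\ell;m_R)$. The recursion for the symbols shows that $\det D(\theta/\ell;m_R)^N$ equals this same factor, times a constant, times the $N$-th powers of the determinants of the operators $\mathcal N^0$ from the earlier steps, with shifted momenta. The function $\operatorname{tr}\log\mathcal N^0(p)$ is smooth. By Poisson summation, the logarithm of the determinant from step $k$ varies with $\theta$ by at most $C\ell_k^{4-r}$. These errors sum to at most $Ct_n^{-6}$. ∎

**Remarks.**

1. The exponents $149/150$ and $1/3$ are not optimal. The two loop term suggests that the true error in (6) is of order $\log\tau$.

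2. The theorem concerns weak bare coupling and $m\ge m_c$. It says nothing about possible continuum limits at strong coupling.

3. The observables treated are the field strength correlations and the twisted partition functions. Correlations of the fermion fields would require further renormalized sources. In particular $m_R$ is characterized by (8), and we do not identify it with a point in the spectrum.

## Appendix A. The free gauge field

We Fourier transform forms using the centers of their cells. Then $d$ is exterior multiplication by $2i\sin(p_\mu/2)$.

Fix a smooth even function $0\le\varrho\le1$ which is one on $[-2,2]$ and zero near $\pm\pi$, and put
$$a_k(p)=1+\varrho(p)\Big(\frac{L^k\sin(p/2L^k)}{\sin(p/2)}-1\Big).$$
The operator $T=T_k$ multiplies the component of a form with index set $I$ by $\prod_{\mu\in I}a_k(p_\mu)$. Thus $T_0=1$, and $TdT^{-1}$ is exterior multiplication by $i\tilde p$, where $\tilde p_\mu=2a_k(p_\mu)\sin(p_\mu/2)$. Put $\mathsf d=TdT^{-1}/|\tilde p|$. For $p\ne0$ we have $\mathsf d^2=0$ and $\mathsf d\mathsf d^*+\mathsf d^*\mathsf d=1$.

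Fix smooth radial functions $u,v\ge0$ with $u^2+v^2=1$, such that $u=1$ for $|p|\le1$ and $u=0$ for $|p|\ge2$. On the fine lattice $u,v$ denote the multipliers $u(Lp),v(Lp)$. Let $J$ be the isometry from coarse to fine fields which sends $e^{ip\cdot y}$ to $L^{-2}e^{ip\cdot x/L}$ for $|p_\mu|<\pi$. On the support of $u$ the coarse $\tilde p$ is $L$ times the fine one. So $Ju$ commutes with $\mathsf d$ and $\mathsf d^*$.

On $j$-forms define $H=L^{2-j}T^{-1}JuT'$. Then $dH=Hd$. Explicitly, and independently of $k$, on the component $I$ we have
$$He^{ip\cdot y}=u(p)\prod_{\mu\in I}\frac{\sin(p_\mu/2L)}{\sin(p_\mu/2)}\ e^{ip\cdot x/L}.\tag{A1}$$
On fine one-forms define $\Gamma=T^{-1}v/|\tilde p|$. For any coarse two-form $F'$ put $F=HF'+d\Gamma\xi_1$ and
$$\Phi(F',\xi)=\big(-v\,\mathsf d^*T'F'+uJ^*\xi_1+v\,\mathsf d\,\xi_0,\ \ v\,\mathsf d^*\xi_1-Ju\,\xi_0\big).$$
Then $TF=JuT'F'+v\,\mathsf d\,\xi_1$. On expanding the squares the cross terms cancel, and we find
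$$\|TF\|^2+\|\Phi\|^2+\big\|v|\tilde p|^{-1}T'dF'\big\|^2=\|T'F'\|^2+\|\xi\|^2 .\tag{A2}$$
Since $\mathcal C_k=T^{-1}\mathsf d\mathsf d^*T^{-1}$, we also have
$$H\mathcal C_{k+1}H^*+d\Gamma(d\Gamma)^*=\mathcal C_k,\qquad HT'^{-2}H^*+d\Gamma(d\Gamma)^*\le T^{-2}.\tag{A3}$$

An *interpolating kernel with prefactor $a$* is a kernel $a\,\mathsf k(x/L-y)$, where $\hat{\mathsf k}$ is supported in $|p|\le2$ and each of its derivatives is $O(1)$. Such a kernel satisfies
$$\sum_y\big|\nabla_x^i\,a\,\mathsf k(x/L-y)\big|\,(1+|x/L-y|)^{r+10}\le O(1)\,a\,L^{-i}.\tag{A4}$$
By Poisson summation it maps constants to constants and affine functions to affine functions. By (A1), $H$ on $j$-forms has an interpolating kernel with prefactor $L^{-j}$.

**Truncation.** All operators in (A2) have smooth symbols, uniformly in $k$. The superscript $R$ means that we delete the kernel beyond distance $R$. For operators belonging to a step this distance is $R_{k+1}$, in coarse units. The change is tiny. There are three special conventions.

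- In the last term on the left of (A2) we truncate only the operator applied to $dF'$. This term then still vanishes on closed forms, which gives (12).

- We write $\Gamma$ as the square of the lattice Laplacian times an operator with smooth symbol, and truncate the latter. So $\Gamma^R\xi_1$ has mean zero.

- Let $W$ be the pullback of forms under $x\mapsto[x]$. It commutes with $d$. By (A1), $H$ is $W$ followed by the scalar convolution whose symbol at $p/L$ is $u(p)\prod_\mu L\sin(p_\mu/2L)/\sin(p_\mu/2)$. We truncate this convolution and adjust its central value so that its sum remains one. Then $dH^R=H^Rd$ and $H^R1=1$, and $H^R$ divides the mean of a one-form by $L$. Also $\|(H^R-H)^*f\|\le Ct^{-6}\|\nabla f\|$.

## Appendix B. The Dirac operator in an external field

We need the block averaged Dirac operator only to second order in the gauge field. Here there is a single flavor.

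### B.1 jets

A *jet* is a translation invariant matrix kernel $\mathcal T(A)=\mathcal T_0+\mathcal T_1(A)+\mathcal T_2(A,A)$ such that
$$\mathcal T(A+d\chi;x,y)=e^{-i\chi(x)}\mathcal T(A;x,y)e^{i\chi(y)}$$
up to terms of third order in $(A,\chi)$. All operations on jets are taken modulo such terms.

Let $|\mathcal T|_r$ be the sum of the absolute values of the coefficients with $x$ fixed, weighted with $(1+\text{diameter})^r$. Jets form a Banach algebra in this norm. A jet is invertible if $\mathcal T_0$ is, since the Neumann series terminates.

In the axial gauge $A-d(A(x,\cdot))$, the field on a bond is the flux of $F$ through a surface in the box spanned by $x$ and the bond. The area of this surface is at most $O(1)$ times their distance. Average the choice of surface over the lattice symmetries, and average over the gauges centered at $x$ and at $y$. Covariance then gives the *normal form*
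$$\mathcal T(A;x,y)=e^{iA(x,y)}\big(\mathcal T^0+\mathcal T^1(F)+\mathcal T^2(F,F)\big)(x,y),\tag{B1}$$
with $\mathcal T^0=\mathcal T_0$. Passing to the normal form, or back, costs at most two powers of the weight.

Define $\mathcal T^R(A)$ by the right side of (B1), with the full exponential, with $F$ replaced by $M^{-1}\sin(MF)$, and with the terms of diameter greater than $R$ deleted. For the Wilson operator this returns $D(A;m)$ exactly.

**Lemma 8.** *Let $|\mathcal T|_r\le C$. Then $\mathcal T^R$ is entire and exactly covariant. Its Taylor polynomial of degree two differs from $\mathcal T$ by a tiny kernel. For $|\operatorname{Im}A|\le M^{-2}$ it is bounded entrywise by $2|\mathcal T^0|$ plus a fixed kernel with row sums at most $C/M$.*

**Proof.** The sine agrees with $F$ to second order, and the deleted terms have weighted sum at most $CR^{6-r}\le Ct^{-6}$. In the strip we have $|e^{iA(x,y)}|\le2$ and $|M^{-1}\sin MF|\le2/M$. ∎

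### B.2 block averaging

Given a jet $D$ on the fine lattice, define $\omega$ as in (13), but with $H$ in place of $H^R$. Let $Q$ and $\bar Q$ be $uJ^*$ and $Ju$, multiplied by the phases $e^{iA'(y,[x])}$ and $e^{iA'([x],y)}$. Define jets in $A'$ on the coarse lattice by
$$\mathcal N=Le^{i\omega}D(HA')e^{-i\omega}+\bar QQ,\qquad\mathcal H=\mathcal N^{-1}\bar Q,\qquad\bar{\mathcal H}=Q\mathcal N^{-1},\qquad\mathcal R(D)=1-Q\mathcal N^{-1}\bar Q .$$
In a heavy step we take $Q=\bar Q=0$. Let $D_0(m)$ be the jet of the Wilson operator, and put
$$D_{k+1}(m)=\mathcal R\big(D_k(m/L)\big).$$

By lemma 9 below, the symbol of $\mathcal N^0$ has a smooth logarithm. Fix $n_0$, depending on $L$ and $m_*$, so large that $(\mathcal N^0)^{-1/2n_0}-1$ has row sums at most $\frac18$. Let $E_1$ be $(\mathcal N^0)^{-1/2n_0}$ multiplied by the phases $e^{iA'([x],[x'])}$. Then $E_1^{n_0}\mathcal NE_1^{n_0}=1+\Xi$, where $\Xi$ vanishes at $A'=0$. Put $E_2=1-\frac12\Xi+\frac38\Xi^2$. As jets,
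$$E_2E_1^{n_0}\,\mathcal N\,E_1^{n_0}E_2=1,\qquad\mathcal N\mathcal H=\bar Q,\qquad\bar{\mathcal H}\mathcal N=Q.\tag{B2}$$
So the substitution (14) completes the square to second order in $A'$, and leaves the operator $\mathcal R(D)$ for the block field.

**Lemma 9.** *Let $L$ be large and then $m_*$ small. The jets $D_k(m)$ exist for $|m|\le2Lm_*$, and*
$$|D_k(m)|_r\le C,\qquad|D_k(m)-D_k(\tilde m)|_r\le C|m-\tilde m|,\qquad|D_{k+1}(0)-D_k(0)|_r\le C2^{-k}.$$
*For an ordinary step with $|m|\le2m_*$, and for a heavy step with $m_*\le m\le2Lm_*$, the symbol of $\mathcal N^0$ is uniformly smooth and has its spectrum in a fixed compact subset of $\mathbb C\setminus(-\infty,0]$. In an ordinary step $\mathcal H^0$ and the transpose of $\bar{\mathcal H}^0$ have interpolating kernels with prefactor $L^{-2}$.*

**Proof.** Let $\mathsf w(p)=\sum_\mu(i\gamma_\mu\sin p_\mu+1-\cos p_\mu)$ and $\mathsf w_k(p)=m+L^k\mathsf w(p/L^k)$.

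At zero field $\mathcal N^0$ has the symbol $LD^0(p)+u(Lp)^2$. With $\mathsf x=LD^0(p/L)$, we find that $\mathcal R(D)^0$ has the symbol $\mathsf x/(\mathsf x+u^2)$ and that $\mathcal H^0=Ju/(\mathsf x+u^2)$. By induction, for $k\ge1$,
$$D_k^0(p;m)=\frac{\mathsf w_k}{u^2+(1+\mathsf c_{k-1}u^2/L)\,\mathsf w_k},\qquad\mathsf c_0=0,\quad\mathsf c_k=1+\mathsf c_{k-1}/L .\tag{B3}$$
At each momentum these are commuting normal matrices.

At $m=0$ the eigenvalues of $\mathsf w_k$ have nonnegative real part and modulus at least $|p|/O(1)$. So the denominator in (B3) is bounded below uniformly in $k$ and $L$. The eigenvalues of $\mathcal N^0$ lie in the closed right half plane and are bounded away from zero. A small mass is a small perturbation of this. In a heavy step the real parts are bounded below by a positive constant. This proves all claims at order zero, with weights of any order.

For the higher orders, write $D=e^{iA}(D^0+D^1+D^2)$ as in (B1), but allow any such representation. Adding a term $D^j$ changes $\mathcal R(D)$ at order $j$ by
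$$(\mathcal SD^j)(F')=L\,\bar{\mathcal H}^0\,D^j(HF')\,\mathcal H^0 .$$
So $\mathcal R(D)$ has a representation with
$$D'^1=\mathcal SD^1+\mathcal F_1(D^0),\qquad D'^2=\mathcal SD^2+\mathcal F_2(D^0,D^1).$$
Here $\mathcal F_1$ is the first order normal form of $\mathcal R(e^{iA}D^0)$. The term $\mathcal F_2$ is the normal form of the purely quadratic jet
$$\mathcal R\big(e^{iA}(D^0+D^1)\big)-e^{iA'}(D'^0+D'^1).$$
Both are built from finitely many products and from $(\mathcal N^0)^{-1}$. They are therefore bounded and Lipschitz on bounded sets, with a loss of at most four powers of the weight.

The weighted row sums of $\bar{\mathcal H}^0$, $\mathcal H^0$ and $H$ are $O(1)L^2$, $O(1)L^{-2}$ and $O(1)L^{-2}$. So on terms of order $j$ the map $\mathcal S$ has norm at most $O(1)L^{1-2j}\le\frac14$. The three bounds now follow, first for $D^1$ with weight $r+10$ and then for $D^2$ with weight $r+6$. ∎

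### B.3 the one loop coefficient

For an invertible jet, the second order term of $-\log\det\mathcal T$ is
$$\tfrac12\langle A,\Pi A\rangle=\tfrac12\operatorname{tr}(\mathcal T_0^{-1}\mathcal T_1)^2-\operatorname{tr}\mathcal T_0^{-1}\mathcal T_2 .$$
It is gauge invariant. Define $\mathsf b(\mathcal T)=\lim_{p\to0}p^{-2}\,\hat\Pi_{22}(p\hat1)$. Thus on a transverse plane wave of long wavelength the form is $\frac12\mathsf b(\mathcal T)\|dA\|^2$.

**Lemma 10.** *In a heavy step $|\mathsf b(\mathcal N)|\le C$. In an ordinary step starting from $D_k(m)$,*
$$\Big|\mathsf b(\mathcal N)-\frac{\log L}{6\pi^2}\Big|\le C(|m|+2^{-k}).$$

**Proof.** Lemma 9 gives the first bound. It also gives the second, with some constant $\mathsf b_\infty$ in place of $\log L/6\pi^2$.

By the Schur formula, $\det\big(LD(HA')\big)=\det\mathcal N\,\det\mathcal R(D)$. Also $H$ preserves $\|F\|$ in the long wavelength limit. Hence for positive mass
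$$\mathsf b(D)=\mathsf b(\mathcal N)+\mathsf b(\mathcal R(D)).$$
Iterate this $k$ times, starting from the Wilson operator with mass $\mu=m_*L^{-k}$. We obtain $|\mathsf b(D_0(\mu))-k\mathsf b_\infty|\le C$.

It remains to do the standard one loop calculation; compare [16]. Let $G=(\mu+\mathsf w(p))^{-1}$. The tadpole does not depend on the external momentum, and the vertex $\partial_2\mathsf w$ does not depend on $p_1$. After an integration by parts,
$$\mathsf b(D_0(\mu))=-\frac12\int_{[-\pi,\pi]^4}\operatorname{tr}\big[(\partial_1G\,\partial_2\mathsf w)^2\big]\frac{d^4p}{(2\pi)^4}.$$
The regions $|p|<\mu$ and $|p|>1$ give bounded contributions. In between, the trace is
$$4\Big(\frac{8p_1^2p_2^2}{|p|^8}-\frac1{|p|^4}\Big)+O\big(\mu|p|^{-5}+|p|^{-3}\big).$$
The spherical average of $p_1^2p_2^2$ is $|p|^4/24$, so the leading term averages to $-\frac83|p|^{-4}$. Therefore
$$\mathsf b(D_0(\mu))=\frac43\cdot\frac1{8\pi^2}\log\mu^{-1}+O(1).$$
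Letting $k\to\infty$ gives $\mathsf b_\infty=\log L/6\pi^2$. ∎
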